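# Common subspaces of $L_p$-spaces with negative exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** If a normed space embeds in $L_{-p}$, in which other spaces $L_{-q}$ must it embed? In particular, is every $k$-intersection body an $m$-intersection body for $m>k$? We prove that $S\subset(0,\infty)$ is the set of all $p$ for which some Banach space embeds in $L_{-p}$ if and only if $S$ is closed and closed under addition. Consequently, convex $k$-intersection bodies are $m$-intersection bodies in all dimensions only when $k$ divides $m$. We also show that the uniform measure on any symmetric convex body is a mixture of linear images of the uniform measure on the two-dimensional sphere. This gives a short proof of the affirmative answer to the Busemann–Petty problem for sections of dimensions 2 and 3.

AMS classification: Primary 46B04, Secondary 52A20, 42A82.

## 1. Introduction

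Suppose that a normed space embeds in $L_p$ for all $p$ from a given set of exponents. In which other spaces $L_q$ does it have to embed?

The exponents between $0$ and $2$ are ordered: for $0<q<p\le2$, every subspace of $L_p$ is isometric to a subspace of $L_q$ [3]. Exponents on opposite sides of $2$ interact much less. Extending a construction of R. Schneider [16], A. Koldobsky [10] found non-Hilbertian spaces isometric to subspaces of $L_q$ for all $q$ in any given compact subset of $(0,\infty)$ containing no even integer. That work grew out of Schoenberg's problem on positive definite functions of a norm, and the same ideas later led him to continue the scale below zero [11].

An $n$-dimensional real normed space *embeds in $L_{-p}$*, $0<p<n$, if $\|x\|^{-p}$ is a positive definite distribution on $\mathbb R^n$. For an integer $p=k$, this holds exactly when the unit ball is a *$k$-intersection body* [12]. The case $k=1$ gives the intersection bodies on which the solution of the Busemann–Petty problem is based. For an infinite-dimensional Banach space $X$, let $\mathcal S(X)$ be the set of $p>0$ such that every finite-dimensional subspace of $X$ of dimension greater than $p$ embeds in $L_{-p}$.

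The known facts suggest that the negative exponents are ordered too. Subspaces of $L_q$, $0<q\le2$, embed in every $L_{-p}$. Every $n$-dimensional normed space embeds in $L_{-p}$ for $n-3\le p<n$, and $\ell_q^n$ with $q>2$ embeds for no smaller $p$ (see [13]). N. Kalton and A. Koldobsky [8] showed that a normed space embedding in $L_{-p}$ is isomorphic to a subspace of $L_{1/2}$, with a constant independent of the dimension. V. Yaskin [19] constructed convex $m$-intersection bodies that are not $k$-intersection bodies, for $k<m<n-3$. In the other direction, E. Milman [14] proved that a body which is both a $k$- and an $l$-intersection body is a $(k+l)$-intersection body. Whether every $k$-intersection body is an $m$-intersection body for all $m>k$ was left open (see [14], [19]), and we know of no earlier counterexample.

We prove that addition is the only law: *the sets $\mathcal S(X)$ are exactly the closed additive subsemigroups of $(0,\infty)$*. Each of them is attained by an arbitrarily small perturbation of the norm of $\ell_2$. For example, in all large dimensions there are smooth convex bodies that are $k$-intersection bodies for $k=3,5,6,8$, but not for $k=4$ or $7$.

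The same examples settle the corresponding question for G. Zhang's smaller classes [20]. By a theorem of E. Grinberg and G. Zhang [6], a body is a *generalized $k$-intersection body* if and only if $\|x\|^{-k}$ is a uniform limit, on the sphere, of finite sums of $(-k)$-th powers of Euclidean norms. Every such body is a $k$-intersection body.

As in [10] and [16], we perturb the Euclidean norm. In place of spherical harmonics we use completely monotone functions, which give conditions independent of the dimension. This idea goes back to I. J. Schoenberg [17], and it was recently used for zonoids by D. Ryabogin and A. Zvavitch [15]. Gaps in the set of admissible powers are known for Hadamard powers of matrices [5] and for powers of special polynomials [18]. The main new step, Lemma 3, produces an arbitrary pattern of gaps. Lemma 4 transfers that pattern to a norm.

## 2. Some properties of completely monotone functions

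A function on the open orthant $(0,\infty)^{N+1}$ is *completely monotone* if it is the Laplace transform of a positive measure on the closed orthant. The measure is unique. An equivalent condition is that $(-1)^{|\alpha|}\partial^\alpha\varphi\ge0$ for all multi-indices $\alpha$. The class is closed under sums, products and finite pointwise limits. It contains $t_i^{-b}$ for $b\ge0$ and $\exp(-ut_i^\beta)$ for $u\ge0$, $0<\beta\le1$. See [1] and [18] for these facts.

Let $\varphi$ be completely monotone and homogeneous of degree $-p/2$, and let $Q_0,\dots,Q_N$ be positive definite quadratic forms on $\mathbb R^n$, $n>p$. By uniqueness, the representing measure of $\varphi$ is homogeneous. Integration in polar coordinates gives a finite positive measure $\nu$ on the simplex $\{\omega\geq 0:\sum\omega_i=1\}$ such that
$$\varphi(Q_0(x),\dots,Q_N(x))=\int\Big(\sum_i\omega_iQ_i(x)\Big)^{-p/2}d\nu(\omega).\tag{1}$$
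This is a mixture of $(-p)$-th powers of Euclidean norms, and hence a positive definite distribution.

The following converse uses Schoenberg's argument. We write $|x|$ for the Euclidean norm.

**Lemma 1.** *Let $\varphi$ be continuous and positive on $[0,\infty)^{N+1}\setminus\{0\}$ and homogeneous of degree $-p/2$. Suppose that $\varphi$ is not completely monotone. Then there is $d>p$ such that $\varphi(|x_0|^2,\dots,|x_N|^2)$ is not a positive definite distribution on $\mathbb R^{d_0}\times\dots\times\mathbb R^{d_N}$ whenever $\min d_i\ge d$.*

*Proof.* Otherwise the function is the Fourier transform of a positive tempered measure $\mu$, for a sequence of dimensions with $\min d_i\to\infty$. Let $G_i$ be independent standard Gaussian vectors in $\mathbb R^{d_i}$. Then
$$\mathbb E\,\varphi\Big(\frac{t_0|G_0|^2}{d_0},\dots,\frac{t_N|G_N|^2}{d_N}\Big)=\int\exp\Big(-\sum_i\frac{t_i|\xi_i|^2}{2d_i}\Big)d\mu(\xi)$$
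is completely monotone in $t$. For fixed $t$, the random variable on the left is at most $C(|G_0|^2/d_0)^{-p/2}$, so its second moment stays bounded for large $d_0$. By the law of large numbers, the left-hand side tends to $\varphi(t)$. Thus $\varphi$ is completely monotone, a contradiction. ∎

Write $A\preceq B$ if $B-A$ is completely monotone. The identity
$$A'B'\pm AB=\tfrac12\big[(A'+A)(B'\pm B)+(A'-A)(B'\mp B)\big]$$
shows that
$$\pm A\preceq A'\quad\text{and}\quad\pm B\preceq B'\quad\text{imply}\quad\pm AB\preceq A'B'.\tag{2}$$

**Lemma 2.** *Let $0<\beta\le1$, $h(y)=(1+y^{\beta/2})^{-1}$ and $w_l(\sigma,\tau)=\sigma^{-\beta}h(\tau/\sigma)^l$. Then $w_0$ and $w_1$ are completely monotone, and $\pm w_l\preceq l\,w_1$ for every integer $l\ge1$.*

*Proof.* Cauchy's formula in the plane cut along the negative axis gives
$$(1+\sqrt y)^{-l}=\int_0^\infty\frac{\rho_l(r)}{y+r}\,dr,\qquad \rho_l(r)=\frac1\pi\operatorname{Im}\,(1-i\sqrt r)^{-l}.$$
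Here $\rho_1>0$. Also $|\rho_l|\le l\rho_1$, because $|\operatorname{Im}\zeta^l|\le l|\operatorname{Im}\zeta|$ for $|\zeta|\le1$. Putting $y=(\tau/\sigma)^\beta$, we get
$$w_l(\sigma,\tau)=\int_0^\infty\frac{\rho_l(r)}{\tau^\beta+r\sigma^\beta}\,dr .$$
The kernel $(\tau^\beta+r\sigma^\beta)^{-1}=\int_0^\infty e^{-u\tau^\beta}e^{-ur\sigma^\beta}du$ is completely monotone, and the lemma follows. ∎

## 3. Main result

We first solve an algebraic model of the problem. For a finite set $V$, let $\mathcal A_V$ be the real commutative algebra generated by variables $z_v$, $v\in V$, subject to $z_v^2=0$. Its elements have the form
$$f=\sum_{B\subset V}f_Bz^B,\qquad z^B=\prod_{v\in B}z_v.$$
We write $f\ge0$ if all coefficients are non-negative, and $f>0$ if all are positive. If $f_\emptyset=1$, the binomial series defines $f^s$ for every real $s$. Its coefficients are polynomials in $s$, and $f^{s+t}=f^sf^t$.

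For example, if $f=(1+z_1+z_2+z_3)^{1/2}$, then $f^s\ge0$ for $s=2,4,6,\dots$, while the coefficient of $z_1z_2z_3$ in $f^3$ is negative. The next lemma does the same for every semigroup.

**Lemma 3.** *Let $S\subset(0,\infty)$ be closed under addition, let $T$ be a non-empty compact subset of $S$, and let $t$ be a non-zero real number outside $S$. Then there are a finite set $V$ and $f\in\mathcal A_V$ with $f_\emptyset=1$ such that $f^s>0$ for all $s\in T$, while $f^t$ has a negative coefficient.*

*Proof.* Call $f$ *admissible* if $f_\emptyset=1$ and $f^s\ge0$ for all $s\in T$. It suffices to find an admissible $f$ for which $f^t$ has a negative coefficient. Indeed, multiplying $f$ by $\prod_v(1+\eta z_v)$ with small $\eta>0$ then makes all the inequalities strict.

Put $a=\min T$. We treat the numbers $t<ja$ by induction on $j=0,1,2,\dots$. If $t<0$, take $f=1+z$. Now let $0<t<ja$.

For each $s\in T$, the number $t-s$ is non-zero, lies outside $S$, and is less than $(j-1)a$. By induction, some admissible element has a negative coefficient in its $(t-s)$-th power. This remains true when $s$ is moved slightly. By compactness, a product of finitely many such elements, in disjoint sets of variables, is an admissible $f\in\mathcal A_V$ such that
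$$f^{t-s}\text{ has a negative coefficient for every }s\in T.\tag{3}$$
If $f^t$ has a negative coefficient, there is nothing more to prove. Assume that $f^t\ge0$.

A non-zero element $\chi\ge0$ defines a probability distribution on the subsets of $V$, with weights proportional to $\chi_B$. Denote the corresponding expectation by $\mathbb E_\chi$.

Fix $s\in T$ and use (3) to choose $D$ with $(f^{t-s})_D<0$. Define a function $u$ on the subsets of $V$ by
$$\sum_Bu(B)\chi_B=(\chi f^{-s})_D,\qquad\chi\in\mathcal A_V.$$
Then $\mathbb E_{f^t}u<0$, and $\mathbb E_{f^sz^C}u\ge0$ for every $C\subset V$. After adding a constant to $u$ and multiplying by a positive number, we have
$$\mathbb E_{f^t}u=0,\qquad \mathbb E_{f^sz^C}u>1\quad\text{for every }C\subset V.\tag{4}$$
These relations persist for nearby points $s\in T$. Hence there are functions $u_1,\dots,u_r$, all with $\mathbb E_{f^t}u_i=0$, such that for each $s\in T$ one of them satisfies (4).

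Let $W$ be the disjoint union of $L$ copies of $V$, and let $F\in\mathcal A_W$ be the product of the corresponding copies of $f$. For a subset $B=(B_1,\dots,B_L)$ of $W$, put
$$U(B)=\sum_{i=1}^r\Big(\frac1L\sum_{l=1}^Lu_i(B_l)\Big)^2-\frac12 .$$
Let $s\in T$ and $C=(C_1,\dots,C_L)\subset W$. Under $\mathbb E_{F^sz^C}$, the set $B_l$ has the distribution defined by $f^sz^{C_l}$. So (4) and Jensen's inequality give $\mathbb E_{F^sz^C}U>0$.

Under $\mathbb E_{F^t}$, the sets $B_l$ are independent and identically distributed, and each $u_i(B_l)$ has mean zero. Therefore $\mathbb E_{F^t}U=-\frac12+O(1/L)$. Fix $L$ so large that this is negative.

Put $\psi=\sum_BU(B)z^{W\setminus B}$. For every $\chi\in\mathcal A_W$ and $C\subset W$,
$$(\psi\chi)_{W\setminus C}=\sum_{B\supset C}U(B)\chi_{B\setminus C}=\sum_BU(B)(\chi z^C)_B .$$
Thus $\psi F^s\ge0$ for all $s\in T$, and $(\psi F^t)_W<0$.

Finally, take one more variable $w$ and put $g=F(1+w\psi)$. Since $w^2=0$,
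$$g^s=F^s+sw\,\psi F^s .$$
Hence $g$ is admissible, and the coefficient of $wz^W$ in $g^t$ is negative. ∎

We now pass from coefficients to homogeneous functions. For a function $\Phi$ on $(0,\infty)^N$, write
$$\widetilde\Phi(\tau_0,\dots,\tau_N)=\Phi(\tau_1/\tau_0,\dots,\tau_N/\tau_0).$$

**Lemma 4.** *Let $T,T'$ be non-empty compact subsets of $(0,\infty)$, let $V=\{1,\dots,N\}$, and let $0<\kappa\le\frac12$. Suppose that $f\in\mathcal A_V$ and $D\subset V$ satisfy*
$$f_\emptyset=1,\qquad f^s>0\ \text{ for }s\in T,\qquad (f^s)_D<0\ \text{ for }s\in T'.$$
*Then there is a positive $C^\infty$ function $\Phi$ on $(0,\infty)^N$, as close to $1$ in $C^2([1,2]^N)$ as we wish, with the following properties.*

(a) *For $s\in T$, the function $(\tau_0^{-\kappa}\widetilde\Phi(\tau))^s$ is completely monotone in $\tau$.*

(b) *For $s\in T'$, the function obtained from $(\tau_0^{-1/2}\widetilde\Phi(\tau))^s$ by the substitution*
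$$\tau_0=t_0+\dots+t_N,\qquad\tau_i=\tau_0+t_i\quad(1\le i\le N)\tag{5}$$
*is not completely monotone in $t$.*

*Proof.* Choose $\beta\in(0,1]$ with $N\beta\le\kappa\min(T\cup T')$, and take $h$ and $w_l$ from Lemma 2. Regard $f$ as an ordinary polynomial, of degree at most one in each variable, and put
$$\Phi(y)=f(\varepsilon h(y_1),\dots,\varepsilon h(y_N)).$$
Since $0<h<1$, this function is positive for small $\varepsilon$. It tends to $1$ in $C^2([1,2]^N)$ as $\varepsilon\to0$.

Near the origin of $\mathbb C^N$ we have $f(z)^s=\sum_\alpha c_\alpha(s)z^\alpha$, with $|c_\alpha(s)|\le CR^{|\alpha|}$ uniformly for $s\in T\cup T'$. If $\alpha$ is the indicator of a set $B$, then $c_\alpha(s)=(f^s)_B$.

Put $w_\alpha=\prod_{i=1}^Nw_{\alpha_i}(\tau_0,\tau_i)$, and write $w_B$ when $\alpha$ is the indicator of $B$. The functions $w_B$ are completely monotone. If $\alpha$ has support $B$, Lemma 2 and (2) give
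$$\pm w_\alpha\preceq\Big(\prod_{i\in B}\alpha_i\Big)w_B.$$
Grouping the terms of the series by their supports, we obtain
$$\tau_0^{-N\beta}\widetilde\Phi^s=\sum_\alpha c_\alpha(s)\varepsilon^{|\alpha|}w_\alpha=\sum_{B\subset V}\varepsilon^{|B|}\big((f^s)_Bw_B+r_B\big),\qquad\pm r_B\preceq C'\varepsilon\,w_B.\tag{6}$$
The constant $C'$ does not depend on $s\in T\cup T'$ or on small $\varepsilon$.

On $T$, the coefficients $(f^s)_B$ are bounded below by a positive number. So (6) is completely monotone for all $s\in T$ once $\varepsilon$ is small. Multiplication by $\tau_0^{N\beta-\kappa s}$, whose exponent is non-positive, proves (a).

Let $s\in T'$ and $\varphi=(\tau_0^{-1/2}\widetilde\Phi)^s$. Since $N\beta\le s/2$, formula (6) shows that $\varphi$ is the difference of the Laplace transforms of two positive measures $\mu_1,\mu_2$. On the other hand,
$$\Big(\prod_{i\in D}\frac{\partial}{\partial y_i}\Big)\Phi^s=\varepsilon^{|D|}\big((f^s)_D+O(\varepsilon)\big)\prod_{i\in D}h'(y_i),$$
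and $h'<0$. For small $\varepsilon$ this derivative has the wrong sign, so $\varphi$ is not completely monotone.

Write (5) as $\tau=At$. The matrix $A$ is invertible and has non-negative entries. The function $\varphi(At)$ is the difference of the Laplace transforms of the images of $\mu_1$ and $\mu_2$ under $A^{\mathsf T}$. If it were completely monotone, uniqueness of the Laplace transform would show that the first image dominates the second. Since $A^{\mathsf T}$ is injective, we would have $\mu_1\ge\mu_2$, and $\varphi$ would be completely monotone. This proves (b). ∎

**Theorem 1.** *A set $S\subset(0,\infty)$ equals $\mathcal S(X)$ for some infinite-dimensional Banach space $X$ if and only if $S$ is closed in $(0,\infty)$ and closed under addition. For every $\delta>0$, one can take $X$ to be $\ell_2$ with a norm satisfying $(1+\delta)^{-1}|x|\le\|x\|\le(1+\delta)|x|$.*

*Proof.* The set $\mathcal S(X)$ is closed by dominated convergence. Additivity is proved in [14] for integers, and the general case is short. Let $p,q\in\mathcal S(X)$, and consider a subspace of finite dimension $n>p+q$. The convolutions of $\|x\|^{-p}$ and $\|x\|^{-q}$ with a Gaussian density are continuous positive definite functions, and so is their product. As the variance tends to zero, the convolutions converge locally in $L_{(p+q)/p}$ and $L_{(p+q)/q}$, respectively, and they stay bounded away from the origin. By Hölder's inequality, the product tends to $\|x\|^{-p-q}$ as a tempered distribution. Hence $p+q\in\mathcal S(X)$.

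Conversely, let $S$ be closed and closed under addition. If $S=(0,\infty)$, take $X=\ell_2$. Otherwise $S$ is bounded away from zero, since the multiples of a sequence tending to zero are dense.

For $t\in(0,\infty)\setminus S$, put
$$S'=S\cup[t+1,\infty),\qquad T=S'\cap(0,2t+2].$$
The set $S'$ is closed under addition and does not contain $t$. The set $T$ is compact, and every element of $S'$ is a finite sum of elements of $T$. Apply Lemma 3 to $S'$, $T$ and $t$. The negative coefficient that it provides remains negative on a compact neighbourhood $T'\subset(0,\infty)$ of $t$.

Countably many of these neighbourhoods $T'_1,T'_2,\dots$ cover $(0,\infty)\setminus S$. Let $f_j\in\mathcal A_{V_j}$ and $T_j$ be the corresponding elements and compact sets. Let $\Phi_j$ be given by Lemma 4 with $\kappa_j=2^{-j-1}$. Products of completely monotone functions are completely monotone, so
$$(\tau_0^{-\kappa_j}\widetilde\Phi_j)^p\ \text{ is completely monotone for all }p\in S\text{ and all }j.\tag{7}$$

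Decompose $\ell_2$ into an orthogonal sum of infinite-dimensional subspaces $H_0$ and $H_{j,v}$, where $j\ge1$ and $v\in V_j$. Let $P_0$ and $P_{j,v}$ be the orthogonal projections. For $x\ne0$, define
$$\psi_j(x)=\log\Phi_j\Big(\Big(1+\frac{|P_{j,v}x|^2}{|x|^2}\Big)_{v\in V_j}\Big),\qquad \|x\|=|x|\exp\Big(-\sum_j\psi_j(x)\Big).$$
The functions $\psi_j$ are even and homogeneous of degree zero. By taking $\Phi_j$ close enough to $1$, we can make $\psi_j$ and its first two derivatives smaller than $\eta2^{-j}$ on the unit sphere. The second derivative of $\|x\|^2$ then differs from $2I$ by $O(\eta)$ at every $x\ne0$. For small $\eta$, the function $\|x\|^2$ is therefore convex, and $\|\cdot\|$ is a norm satisfying the required inequalities. Let $X$ be $\ell_2$ with this norm.

Let $p\in S$. Since $\sum\kappa_j=\frac12$, statement (7) shows that each partial product
$$|x|^{-p}\exp\Big(p\sum_{j\le J}\psi_j(x)\Big)$$
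is a homogeneous completely monotone function of the positive definite forms $|x|^2$ and $|x|^2+|P_{j,v}x|^2$. By (1), it is positive definite on every finite-dimensional subspace of dimension greater than $p$. The partial products converge to $\|x\|^{-p}$ uniformly on the sphere. Hence $p\in\mathcal S(X)$.

Let $p\notin S$, and choose $j$ with $p\in T_j'$. On the subspace $H_0\oplus\bigoplus_{v\in V_j}H_{j,v}$, all the functions $\psi_l$ with $l\ne j$ are constant. There $\|x\|^{-p}$ is a positive multiple of the function in Lemma 4(b), evaluated at $t_0=|P_0x|^2$ and $t_v=|P_{j,v}x|^2$. By Lemma 1, some finite-dimensional subspace of dimension greater than $p$ does not embed in $L_{-p}$. Hence $p\notin\mathcal S(X)$. ∎

**Corollary.** *Let $k_1,\dots,k_r,m$ be positive integers, and suppose that $m$ is not a sum of numbers $k_i$, repetitions allowed. Let $\delta>0$. Then for all sufficiently large $n$ there is an origin-symmetric convex body in $\mathbb R^n$, with $C^\infty$ boundary and within Banach–Mazur distance $1+\delta$ of the Euclidean ball, which is a generalized $k_i$-intersection body for every $i$ but is not an $m$-intersection body.*

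*Proof.* Apply the construction to the semigroup generated by $k_1,\dots,k_r$, and choose $j$ with $m\in T'_j$. Restrict the norm to a sum of subspaces of $H_0$ and $H_{j,v}$, $v\in V_j$, each of finite dimension at least the number $d$ from Lemma 1. Every large $n$ occurs as the total dimension. The restricted norm is $C^\infty$ away from the origin, and its unit ball is not an $m$-intersection body. By (1) and (7), each function $\|x\|^{-k_i}$ is a mixture of $(-k_i)$-th powers of Euclidean norms. ∎

Together with Milman's theorem, the corollary determines all inclusions between finite intersections of these classes that hold in every dimension. The answer is the same for star bodies and for convex bodies, and the same for Koldobsky's and for Zhang's classes.

We end with the exponents that are forced by the dimension. As mentioned above, every symmetric convex body in $\mathbb R^n$ is an $(n-2)$- and an $(n-3)$-intersection body. The same statement for Zhang's classes is equivalent to the Busemann–Petty problem for sections of dimensions 2 and 3 [20]. These are the cases left open by J. Bourgain and G. Zhang [2], who gave a negative answer for sections of dimension at least 4.

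To the best of our recollection, an affirmative answer in these two cases was announced in 2026 by C. Lin, Y.-D. Liu and G. Xiong. We have not been able to consult that work, and we claim no priority for the last assertion of Theorem 2. Identity (8) below is a version of the dimensional reduction formula of D. Brydges and J. Imbrie [4] for branched polymers; see also [7] and [9].

**Theorem 2.** *Let $K$ be an origin-symmetric convex body in $\mathbb R^n$. There is a random linear map $M:\mathbb R^3\to\mathbb R^n$ such that $M\theta$ is uniformly distributed in $K$ when $\theta$ is independent of $M$ and uniform on $S^2$.*

*Moreover, let $k\in\{2,3\}$, $k<n$, and let $L$ be an origin-symmetric convex body with $\operatorname{vol}_k(K\cap H)\le\operatorname{vol}_k(L\cap H)$ for all $k$-dimensional subspaces $H$. Then $\operatorname{vol}_nK\le\operatorname{vol}_nL$.*

*Proof.* Let $a_1,\dots,a_N$ span $\mathbb R^n$, and let $M$ be the matrix with columns $u,v,w$. For functions $f_1,\dots,f_N$ of one variable, put
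$$P(M)=\pi^{-n}\sum_{|I|=n}\det(a_i:i\in I)^2\prod_{i\in I}\big(-f_i'(|M^{\mathsf T}a_i|^2)\big)\prod_{i\notin I}f_i(|M^{\mathsf T}a_i|^2).$$
We claim that, for $f_i\in C_c^\infty(\mathbb R)$,
$$\iint P(u,v,w)\,dv\,dw=\prod_{i=1}^Nf_i(\langle a_i,u\rangle^2).\tag{8}$$

First take $f_i(t)=e^{-\lambda_it}$ with $\operatorname{Re}\lambda_i>0$, and put $\Lambda=\sum\lambda_ia_ia_i^{\mathsf T}$. By the Cauchy–Binet formula,
$$P(M)=\pi^{-n}\det\Lambda\,\exp(-\operatorname{tr}M^{\mathsf T}\Lambda M).$$
The Gaussian integral over $v,w$ equals $\pi^n/\det\Lambda$, so (8) holds in this case. Both sides of (8) are linear in each $f_i$. Every function in $C_c^\infty(\mathbb R)$ is an integral of the functions $e^{-(1+i\xi)t}$ against a Schwartz function of $\xi$. Thus (8) follows from Fubini's theorem.

Suppose that $K=\{x:|\langle a_i,x\rangle|\le1\text{ for all }i\}$ is a polytope. Take each $f_i$ non-increasing on $[0,\infty)$, equal to $1$ on $[0,1-\eta]$ and equal to $0$ on $[1,\infty)$. Then $P\ge0$, the function $P$ is invariant under $M\mapsto MO$ for $O\in O(3)$, and $M(S^2)\subset K$ on its support. If $M$ has density proportional to $P$, then $M\theta$ has the same distribution as $u$, whose density is proportional to (8). Let $\eta\to0$, and then approximate a general $K$ by polytopes. The first assertion follows by weak compactness.

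For the second assertion, put $g(x)=\|x\|_L^{-k}-\|x\|_K^{-k}$. By hypothesis, $g$ has a non-negative integral over the unit sphere of every $k$-dimensional subspace. Since $g$ is homogeneous of degree $-k$, a linear change of variables gives
$$\int_{S^{k-1}}g(M\theta)\,d\theta\ge0$$
whenever $M$ is injective on $\mathbb R^k\subset\mathbb R^3$. This is the case for almost every $M$.

The function $g$ is locally integrable because $k<n$. By (8) and the invariance of $P$, it has a non-negative integral against each of the densities constructed above. Passing to the limit gives $\int_Kg\ge0$. In polar coordinates this reads
$$\int_{S^{n-1}}\|x\|_K^{-n}\,dx\le\int_{S^{n-1}}\|x\|_K^{-n+k}\|x\|_L^{-k}\,dx,$$
and Hölder's inequality yields $\operatorname{vol}_nK\le\operatorname{vol}_nL$. ∎

We have not determined which sets of exponents occur in a fixed dimension, and the dimensions in the corollary are not optimized. A convex 2-intersection body that is not a 3-intersection body must have dimension at least 7. We do not know whether there is one in $\mathbb R^7$.
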